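# Hyperbolic Volume and the Determinant of an Alternating Link

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Vol–Det conjecture of Champanerkar, Kofman and Purcell: every hyperbolic alternating link $L$ satisfies $\operatorname{Vol}(S^3\setminus L)<2\pi\log\det L$. We introduce a weighted count of tetrahedra for Heegaard diagrams, find its exact minimum for finite covers of the figure eight knot complement, and deduce that it bounds the volume of any hyperbolic link. For a link diagram, we show that this count is less than $2\pi$ times the logarithm of the number of spanning trees.

Dunfield [10] observed that the volume of an alternating knot is strongly correlated with the logarithm of its determinant. Stoimenow [22] proved that $\det L\ge 2\cdot1.0355^{\operatorname{Vol}(S^3\setminus L)}$ for hyperbolic alternating links. Champanerkar, Kofman and Purcell [6] conjectured that
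$$\operatorname{Vol}(S^3\setminus L)<2\pi\log\det L,$$
and showed that no smaller constant can replace $2\pi$. The inequality is known for knots with at most 16 crossings [6], for 2-bridge links and alternating 3-braids [3], for highly twisted links [3, 11], and for some other infinite families [5]. To our knowledge, the general case has remained open. We prove it in Section 5.

Our starting point is the argument of Anisov [1]. The figure eight knot complement $N_1$ is made of regular ideal tetrahedra, and these have the largest possible volume. Hence no triangulation of a finite cover of $N_1$ has fewer tetrahedra than the geometric one. We apply this idea to a finer count, in which a tetrahedron with a prescribed dihedral angle contributes the largest volume that this angle allows. Straightening does not preserve the prescribed angle sums, so a state sum takes its place.

Section 1 fixes the notation. Section 2 compares the new count with the number of perfect matchings of a plane graph. Section 3 finds its exact minimum for covers of $N_1$. In Section 4 these covers are made to imitate an arbitrary closed hyperbolic 3-manifold, and Section 5 passes to links.

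## 1. Definitions

For $0\le s\le1$ put
$$v(s)=-2\int_0^{\pi s}\log(2\sin u)\,du .$$
For $s\le1/2$, this is the largest volume of an ideal tetrahedron with a dihedral angle $2\pi s$. We have $v(0)=v(1)=0$, $v(1-s)=-v(s)$ and $|v(s)|\le C\sqrt s$. The maximum of $v$ is attained only at $s=1/6$. It equals the volume $v_3\approx1.0149$ of the regular ideal tetrahedron [23, Chap. 7]. For a vector $p=(p_x)$ we write $v(p)=\sum_xv(p_x)$.

**Definition 1.** Let $G$ be a finite bipartite graph with black and white vertices; multiple edges are allowed. A *weighting* is a nonnegative function $p$ on the edges whose sum at each vertex is at most 1. Its *mass* is $\sum p_x$. It is *perfect* if the sum at each vertex equals 1. Let $\Phi(G)$ be the maximum of $v(p)$ over perfect weightings ($-\infty$ if there are none), and let $Z(G)$ be the number of perfect matchings.

By Birkhoff's theorem, the perfect weightings form the convex hull of the perfect matchings.

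**Lemma 1.** *The function $\sum v(s_i)$ is concave on the simplex $s_i\ge0$, $\sum s_i=1$.*

*Proof.* Since $v''(s)=-2\pi^2\cot\pi s$, we must show that $\sum u_i^2\cot\pi s_i\ge0$ at interior points whenever $\sum u_i=0$. This is clear if all $s_i\le1/2$. If $s_1>1/2$, the Cauchy–Schwarz inequality and the superadditivity of the tangent give
$$u_1^2\le\sum_{i>1}\tan\pi s_i\cdot\sum_{i>1}u_i^2\cot\pi s_i\le-\tan\pi s_1\sum_{i>1}u_i^2\cot\pi s_i .\qquad\square$$

For an integer $N\ge2$ put $q=e^{\pi i/N}$ and $[j]=(q^j-q^{-j})/(q-q^{-1})$. Then $[N]=0$, and $[N-j]=[j]>0$ for $0<j<N$. The Gaussian binomial coefficients are defined by
$$\prod_{j=1}^n(1+q^{n+1-2j}z)=\sum_k{n\brack k}z^k. \tag{1}$$
They equal $[n]!/([k]!\,[n-k]!)$ for $n<N$; in particular, ${N-1\brack k}=1$. Put $\{j\}!=\prod_{i=1}^j2\sin(\pi i/N)$. Then $\{N-1\}!=N$, and comparison with the integral gives
$$-\log\{j\}!=\frac N{2\pi}\,v(j/N)+O(\log N),\qquad 0\le j<N. \tag{2}$$

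**Definition 2.** Let $Y$ be a compact connected oriented 3-manifold whose boundary is divided into two nonempty unions of tori, $\partial_-Y$ and $\partial_+Y$. Build $Y$ from $\partial_-Y\times[0,1]$ by attaching $g$ 1-handles and then $g$ 2-handles. The resulting *Heegaard diagram* $H$ consists of the middle surface $\Sigma$, the belt circles $\alpha_1,\dots,\alpha_g$ of the 1-handles, and the attaching circles $\beta_1,\dots,\beta_g$ of the 2-handles. For a closed manifold we use one 0-handle and one 3-handle as well.

The intersection points of the curves, assumed transverse, are called *nodes*. The components of the complement of the curves in $\Sigma$ are *regions*. We regard $H$ as a bipartite graph, with the curves as vertices and the nodes as edges. This defines weightings of $H$ and the number $\Phi(H)$.

If a handle decomposition has additional 0-handles, they can be cancelled against the 1-handles of a spanning forest. Additional 3-handles are treated dually. This erases the curves of the cancelled handles and leaves the other curves unchanged.

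**Theorem 1** (Reidemeister–Singer; see [13, 20]). *Any two Heegaard diagrams of $(Y,\partial_-Y,\partial_+Y)$ are related by homeomorphisms and by the following moves and their inverses:*

- *a finger move of an $\alpha$-curve across a $\beta$-curve, creating a bigon;*
- *a slide of one curve over another of the same family;*
- *a stabilization.*

## 2. Plane graphs: a lower bound for the number of matchings

**Theorem 2.** *If a plane bipartite graph $G$ has a perfect matching, then $\Phi(G)\le2\pi\log Z(G)$. If $Z(G)\ge2$, then $\Phi(G)\le\pi\log(Z(G)^2-2)$.*

The proof evaluates a web of Murakami, Ohtsuki and Yamada [17] at a root of unity, in the ladder form of Cautis, Kamnitzer and Morrison [4]. The relation between webs and tuples of matchings is discussed in [9].

*Proof.* Draw $G$ so that the edges leave black vertices upwards and enter white vertices from below. Make each local minimum on an edge a new black vertex, and each local maximum a new white vertex. An edge of weight $s$ becomes a path with weights $s,1-s,\dots,s$, so neither $Z$ nor $\Phi$ changes. We may therefore assume that all edges are monotone and that the vertices have distinct heights.

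Let $p$ be a rational perfect weighting, and take $N$ such that $m=(N-1)p$ is integral. Let $T$ be the number of ordered $(N-1)$-tuples of perfect matchings that use each edge $x$ exactly $m_x$ times. We claim that
$$T\ge\prod_{w}\Bigl(\frac{[N-1]!}{\prod_{x\ni w}[m_x]!}\Bigr)^{1/2}=\frac{N^{|G|/2}}{\prod_x\{m_x\}!}, \tag{3}$$
where $w$ runs over the $|G|$ vertices. Since $T\le Z(G)^{N-1}$, the first assertion follows from (2) and (3) as $N\to\infty$, because rational weightings are dense.

Take a large number $n$ of *positions*. We define two vector spaces graded by $a\in\{0,\dots,N-1\}^n$. On each there are operators $E_i$, moving one unit from position $i+1$ to position $i$, and $F_i$, moving one unit back.

The first space has a basis of tuples $(S_1,\dots,S_{N-1})$ of subsets of $\{1,\dots,n\}$. Here $a_i$ is the number of subsets containing $i$. Let $e_i^s$ replace $i+1$ by $i$ in $S_s$, and let $f_i^s$ do the reverse; both give zero when the replacement is impossible. Put
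$$h_i^s=1_{i\in S_s}-1_{i+1\in S_s},\qquad \kappa_i^s=\tfrac12\Bigl(\sum_{t<s}h_i^t-\sum_{t>s}h_i^t\Bigr),$$
$$E_i=\sum_sq^{\kappa_i^s}e_i^s,\qquad F_i=\sum_sq^{\kappa_i^s}f_i^s .$$
This is the usual tensor power of the exterior representation of $U_q(\mathfrak{gl}_n)$.

The second space has one basis vector for each degree $a$. On it, $E_i$ acts with coefficient $\sqrt{[a_i+1][a_{i+1}]}$ and $F_i$ with coefficient $\sqrt{[a_i][a_{i+1}+1]}$. These coefficients vanish when the new degree is out of range, since $[0]=[N]=0$.

In both spaces we have, in degree $a$,
$$E_iF_j-F_jE_i=\delta_{ij}[a_i-a_{i+1}].$$
For the first space this is standard. For the second it follows from $[a][b+1]-[a+1][b]=[a-b]$.

In both spaces, the degree $a^0=(N-1,\dots,N-1,0,\dots,0)$ is spanned by one vector. Every $E_i$ kills this vector, and no $F_i$ has a nonzero image in this degree. So a word in the operators that returns to degree $a^0$ acts there by a scalar, which can be computed by moving all the $E_i$ to the right. This scalar is the same in both spaces.

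Call $E_i^r/[r]!$ and $F_i^r/[r]!$, for $r<N$, *transfers of $r$ units*. In the first space, the summands of $E_i$, and likewise those of $F_i$, have square zero and commute up to $q^{\pm2}$. Hence a transfer is a sum over all ways to move an element in $r$ distinct subsets, with coefficients of absolute value 1. In the second space, a transfer from a position holding $a$ to a position holding $b$ has coefficient
$$\Bigl({a\brack r}{b+r\brack r}\Bigr)^{1/2}.$$

Now sweep $G$ upwards by a horizontal line. Start in degree $a^0$, with one full position for each black vertex and sufficiently many empty ones. Each edge $x$ meeting the line occupies a position holding $m_x$, in the left-to-right order. The other positions are spare, and each is full or empty.

A spare position can be exchanged with a neighbour by a single transfer. In the first space this transfer involves no choice, and in the second its coefficient is 1. At a black vertex, bring in a full spare position and split it successively, using empty ones. At a white vertex, merge the positions of its edges into a full position. At the end, restore the degree $a^0$ by exchanges.

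In the first space the resulting scalar is a sum of $T$ numbers of absolute value 1, since the history of each subset $S_s$ is a perfect matching. In the second space, each splitting or merging contributes the square root of a binomial coefficient, and their product is the middle term of (3). This proves (3).

Suppose now that $Z(G)\ge2$. Superimposing two perfect matchings gives a configuration of doubled edges and even cycles, and
$$Z(G)^2=\sum2^{\#\text{cycles}},$$
where the sum is over all such configurations. Choose a cycle in one of them, and two points off $G$ on opposite sides of it. The double cover of the sphere branched at these points is a sphere, so the preimage $\widetilde G$ of $G$ is a plane graph.

A perfect matching of $\widetilde G$ projects to a configuration. A doubled edge has one lift to a matching. A cycle has two lifts if its preimage is disconnected, and none otherwise. Thus $Z(\widetilde G)\le Z(G)^2-2$. Since weightings lift,
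$$2\Phi(G)\le\Phi(\widetilde G)\le2\pi\log Z(\widetilde G).\qquad\square$$

## 3. Covers of the figure eight knot complement: exact values

The manifold $N_1=\mathbb H^3/\Lambda$ consists of two regular ideal tetrahedra, with six dihedral angles around each edge [23]. In the resulting tessellation of $\mathbb H^3$, the ideal vertices can be coloured $1,2,3,4$ so that every tetrahedron has all four colours: colour one tetrahedron and extend by reflections. A subgroup of finite index in $\Lambda$ preserves the colours.

By a *coloured cover* we mean the compact core $Y$ of a finite cover of $N_1$ whose group preserves the colours. Let $\partial_-Y$ consist of the tori of colours 1 and 2, and $\partial_+Y$ of the others.

Suppose that $Y$ has $t$ tetrahedra. In each of them take the quadrilateral separating the edge 12 from the edge 34. These quadrilaterals form a Heegaard surface. The meridians of the edges of type 12 are the $\alpha$-curves, and those of the edges of type 34 are the $\beta$-curves. The resulting diagram $H_0$ has one node in each tetrahedron and six nodes on each curve. Its regions correspond to the remaining edges, and they are hexagons. The constant weighting $1/6$ gives $\Phi(H_0)=tv_3$.

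**Theorem 3.** *Every Heegaard diagram $H$ of a coloured cover with $t$ tetrahedra satisfies $\Phi(H)\ge tv_3$. Thus the minimum of $\Phi$ over its diagrams is exactly its volume.*

The proof uses a state sum modelled on the invariants of Kuperberg [16] and Kashaev [14]. Its phases come from the index formula of Heegaard Floer theory; compare [19]. We prove everything that we need about it.

Let $H$ be any diagram as in Definition 2. A *state* is a nonnegative integer function $m$ on the nodes with sum $N-1$ along every curve. A *domain* is an integer function $D$ on the regions. At a node $x$, let $D_1,\dots,D_4$ be its values on the four quadrants, listed counterclockwise starting from an $\alpha$-arc. Put
$$\partial_xD=D_1-D_2+D_3-D_4,\qquad \overline D_x=\tfrac14(D_1+D_2+D_3+D_4).$$
The sum of $\partial_xD$ along any curve telescopes to zero.

For a region $R$, let $e(R)$ be its Euler characteristic minus a quarter of its number of corners. Extend $e$ linearly to domains. Orient the curves arbitrarily, and let $\sigma_x=\pm1$ be the sign of the node $x$.

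The form $B(D,D')=\sum_x\partial_xD\cdot\overline{D'}_x$ is symmetric. Indeed,
$$B(D,D')-B(D',D)=\tfrac12\sum_x\bigl((D_1+D_3)(D'_2+D'_4)-(D_2+D_4)(D'_1+D'_3)\bigr).$$
Each summand splits into four terms, one for each arc at $x$, and each arc contributes opposite terms at its two ends.

Two states $m,m'$ are *equivalent* if $m'=m+\partial D$ for some domain $D$. Put
$$\varphi(m,D)=\exp\Bigl(\frac{2\pi i}N\Bigl(\sum_x(m_x+m'_x)\overline D_x-e(D)\Bigr)\Bigr)\prod_x\sigma_x^{\partial_xD}.$$
This does not depend on the orientations of the curves. The symmetry of $B$ gives
$$\varphi(m,D+D')=\varphi(m,D)\,\varphi(m',D').$$

Call an equivalence class *admissible* if $\varphi(m,D)=1$ whenever $\partial D=0$. This condition does not depend on the state $m$ in the class. In an admissible class, $\varphi(m,D)$ depends only on $m$ and $m'$, and we denote it by $\varphi(m,m')$. The number
$$N^g\,\Bigl|\sum_{m'\sim m}\frac{\varphi(m,m')}{\prod_x\{m'_x\}!}\Bigr| \tag{4}$$
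depends only on the class. Let $I_N(H)$ be its maximum over the admissible classes, or 0 if there are none.

**Lemma 2.** *The number $I_N(H)$ depends only on $(Y,\partial_-Y,\partial_+Y)$ and $N$.*

*Proof.* We check the moves of Theorem 1. In each case, the states of the old diagram extend to *old states* of the new one. The old domains correspond bijectively to the new domains with $\partial_xD=0$ at all new nodes. We show that this correspondence preserves $\varphi$, and that the remaining states cancel in (4).

*Stabilization.* The new node has weight $N-1$ in every state. If $D=u$ on the region concerned, the expression in the exponent of $\varphi$ increases by $2(N-1)u+2u$, so $\varphi$ is unchanged. The new factor $1/\{N-1\}!=1/N$ is compensated by the increase of $g$.

*Finger move.* Let $x,y$ be the new nodes. The old states are those with $m_x=m_y=0$. Let an old domain have values $u_1,u_2,u_3$ on the three consecutive regions involved. The corresponding new domain has the value $u_0=u_1+u_3-u_2$ on the bigon. The change in $e(D)$ is $(u_0-u_1+u_2-u_3)/2=0$, so $\varphi$ is preserved.

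Now fix $n=m_x+m_y\ge1$ and all other weights. Adding the bigon moves one unit between $x$ and $y$, with phase $-q^{n-1}$. These states contribute a multiple of
$$\sum_k{n\brack k}(-q^{\pm(n-1)})^k,$$
which vanishes by (1).

*Slide.* Slide $\alpha_1$ over $\alpha_2$; the case of $\beta$-curves is the same. After finger moves, we may assume that the band misses the $\beta$-curves. Let $y_1,\dots,y_s$ be the nodes on $\alpha_2$, in order starting from the band. Let $y_1',\dots,y_s'$ be their copies on the new curve. The old states are those vanishing at all $y_i'$.

Let an old domain have the value $u_1$ on the region containing the band, and $u_2$ on the region across $\alpha_1$ at its foot. The corresponding new domain is obtained by adding $u=u_2-u_1$ on the band and on the thin annulus along $\alpha_2$. This increases each $\overline D_{y_i}$ by $u/2$. The first region is cut along an arc and the second gains four corners, so $e(D)$ changes by $u_1-u_2=-u$. The expression in the exponent increases by $(N-1)u+u$, and $\varphi$ is preserved.

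For the other states, fix the sums $t_i=m_{y_i}+m_{y_i'}$ and the weights at all other nodes. Then the numbers $k_i=m_{y_i'}$ have a fixed sum $k$, where $1\le k\le N-1$ and $\sum t_i=N-1+k$. Apart from this they are subject only to $0\le k_i\le t_i$.

The thin rectangle with corners $y_i,y_i',y_{i+1},y_{i+1}'$ moves one unit between $k_i$ and $k_{i+1}$. The direction of this move is the same for all $i$, and its phase is $q^{t_i+t_{i+1}}$. So these states contribute a multiple of
$$\sum_{k_1+\dots+k_s=k}\ \prod_i{t_i\brack k_i}\,q^{\pm k_i(\sum_{j>i}t_j-\sum_{j<i}t_j)}={N-1+k\brack k}.$$
The equality follows by dividing the product (1) into blocks of lengths $t_i$. The right side is $[N][N+1]\cdots[N-1+k]/[k]!=0$. $\square$

*Proof of Theorem 3.* Every state gives a perfect weighting $m/(N-1)$, and the number of states is polynomial in $N$. Hence (2) gives
$$\limsup_{N\to\infty}\frac{2\pi}N\log I_N(H)\le\Phi(H). \tag{5}$$
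By Lemma 2, it remains to estimate $I_N(H_0)$ from below.

Let $N=6j+1$, and let $m$ be the constant state $j$. For a hexagonal region $R$,
$$2\sum_xm_x\overline R_x-e(R)=3j+\tfrac12=\tfrac N2 .$$
The product of the signs at its six corners is $-1$. These two contributions to $\varphi$ cancel. Therefore, for every domain $D$,
$$\varphi(m,D)=\exp\bigl(2\pi iB(D,D)/N\bigr).$$
In particular, the class of $m$ is admissible. By symmetry, $B(D,D)=Q(\partial D)$ for a real quadratic form $Q$ on the lattice $\mathcal L=\{\partial D\}\subset\mathbb R^t$. Neither $Q$ nor $\mathcal L$ depends on $N$. Thus
$$I_N(H_0)\ge(\{j\}!)^{-t}\,\Bigl|\sum_{u\in\mathcal L}e^{2\pi iQ(u)/N}\prod_xb_N(u_x)\Bigr|,\qquad b_N(k)=\frac{\{j\}!}{\{j+k\}!},$$
where $b_N(k)=0$ unless $0\le j+k<N$.

The function $\log(2\sin\pi s)$ vanishes at $s=1/6$ and has derivative $\sqrt3\pi$ there. Hence $b_N(k)\to\exp(-\sqrt3\pi y^2/2)$ whenever $k/\sqrt N\to y$. We also have $b_N(k)\le Ce^{-ck^2/N}$ with $C,c>0$ independent of $N$. For $|k|\le N/12$ this follows from the same simple zero. For the other $k$ it follows from (2), because *the regular tetrahedron is the unique maximum of $v$*.

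Let $r$ be the rank of $\mathcal L$. By dominated convergence, $N^{-r/2}$ times the last sum tends to a positive multiple of
$$\int_{\mathcal L\otimes\mathbb R}\exp\Bigl(-\frac{\sqrt3\pi}2|y|^2+2\pi iQ(y)\Bigr)dy .$$
Diagonalizing $Q$ shows that this Gaussian integral is nonzero. By (2), we obtain
$$\log I_N(H_0)\ge\frac N{2\pi}\,tv_3-O(\log N).$$
Together with (5), this proves the theorem. $\square$

## 4. Closed manifolds: an upper bound for the volume

**Theorem 4.** *Let $H$ be a Heegaard diagram of genus $g$ of a closed oriented hyperbolic 3-manifold $X$. Then $H$ has a weighting $p$ of mass $g-1$ such that*
$$\operatorname{Vol}X\le v(p)+g\,v(1/g).$$

We shall construct coloured covers with diagrams that look like covers of $H$ almost everywhere. Finite approximations of measure preserving actions were used for simplicial volume in [12]. The next lemma is a weak form of a theorem of Bowen and Tucker-Drob [2], and we include a proof.

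**Lemma 3.** *Let $\Lambda=\pi_1N_1$ act by homeomorphisms on a compact metric space $\mathcal Z$, preserving a Borel probability measure. Let $\Lambda_1\subset\Lambda$ have finite index, let $S\subset\Lambda_1$ be finite, and let $\eta>0$. Then there are a finite transitive $\Lambda_1$-set $A$ and a map $\psi\colon A\to\mathcal Z$ such that, for all but $\eta|A|$ points $a\in A$,*
$$\operatorname{dist}(\psi(sa),s\psi(a))<\eta\quad\text{for all }s\in S.$$

*Proof.* It suffices to construct finite $\Lambda$-sets and maps for which the mean error tends to zero for each generator. By uniform continuity, the same then holds for each element of $\Lambda$, and we can select a suitable $\Lambda_1$-orbit.

Since $N_1$ fibers over the circle, $\Lambda=F\rtimes\langle\tau\rangle$ with $F$ free of rank two. Choose a finite list of points of $\mathcal Z$ whose empirical measure is close to the invariant one. A free generator of $F$ carries this empirical measure to a nearby measure. The transport distance between the two is realized by a permutation of the list, by Birkhoff's theorem. These permutations define an action of $F$ with arbitrarily small mean error on any prescribed finite subset of $F$.

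Pass to a suitable orbit, and then to a set $F/F_0$ mapping onto it, with $F_0$ characteristic of finite index. We obtain a map $\psi\colon F/F_0\to\mathcal Z$ with the same property. The action on $F/F_0$ extends to $\Lambda$, with $\tau$ acting by conjugation.

Let $\Lambda$ act on $\mathbb Z/l$, with $F$ acting trivially and $\tau$ adding 1. On $F/F_0\times\mathbb Z/l$ put
$$\psi'(a,j)=\tau^j\psi(\tau^{-j}a),\qquad0\le j<l.$$
This map commutes with $\tau$ unless $j=l-1$. Its error for $f\in F$ is controlled by the errors of $\psi$ for the elements $\tau^{-j}f\tau^j$, $0\le j<l$. Choose first $l$ large and then $\psi$ sufficiently accurate. $\square$

Let $\mathcal C$ be the PL cell decomposition of $X$ given by $H$. It has one vertex, $g$ edges, $g$ 2-cells and one 3-cell. The sides of its 2-cells correspond to the nodes of $H$. Until the end of this section, the constants in $O(\cdot)$ do not depend on $\varepsilon$.

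**Lemma 4.** *For every small $\varepsilon>0$ there is a coloured cover $Y$, with $t$ tetrahedra, and a cell decomposition of $Y$ with the following properties, where $d=tv_3/\operatorname{Vol}X$.*

1. *Some cells are designated as lifts of cells of $\mathcal C$. Each cell of $\mathcal C$ has $d+O(\varepsilon t)$ lifts.*
2. *All cells having a lift in their boundary are lifts. They are arranged around it as the corresponding cells are in $\mathcal C$.*
3. *There are $O(\varepsilon t)$ other cells, including all cells of $\partial Y$. The 2-cells have altogether $O(\varepsilon t)$ sides along edges that are not lifts.*

*Proof. Step 1: a net.* Write $X=\mathbb H^3/\Gamma$, and fix $\rho>0$ with $100\rho$ less than the injectivity radius. Choose a finite subset of $X$ whose preimage $P\subset\mathbb H^3$ is $\rho$-dense. Label the points of $P$ by their $\Gamma$-orbits. Nearby points have different labels, so for a generic choice no point of $\mathbb H^3$ has more than four nearest points in $P$.

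Let $\mathcal V$ be the resulting Voronoi decomposition of $X$. Each of its cells is determined by the labels of its nearest points, and its local combinatorics is stable under small perturbations of $P$. Fix $r>0$ such that $3r$ is less than $\rho$ and less than the minimal distance in $P$.

The compact space $\mathcal Z=\mathrm{PSL}_2(\mathbb C)/\Gamma$ parametrizes labelled copies $zP$ of $P$. The group $\Lambda$ acts on it, preserving the Haar measure.

Take a $\Lambda$-invariant family of horoballs at the cusps. Choose them so small that they are $200\rho$ apart and that their $100\rho$-neighbourhoods occupy at most an $\varepsilon$ fraction of the volume of $N_1$. Let $\Omega$ be the complement of their interiors.

By residual finiteness, there is a colour preserving subgroup $\Lambda_1$ of finite index whose nontrivial elements move every point within $100\rho$ of $\Omega$ by more than $100\rho$. Choose a compact set $K$ with $\Lambda_1K=\Omega$. Apply Lemma 3 to
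$$S=\{s\in\Lambda_1:\operatorname{dist}(K,sK)\le100\rho\},$$
with $\eta$ to be chosen last. Let $\Lambda'$ be the stabilizer of a point $a_0\in A$, and let $Y$ be the corresponding coloured cover.

For $\lambda\in\Lambda_1$ put $P_\lambda=\lambda\psi(\lambda^{-1}a_0)P$. Then $P_{\lambda'\lambda}=\lambda'P_\lambda$ for $\lambda'\in\Lambda'$. From each $P_\lambda$ take the points within $\rho$ of $\lambda K$. In the union of these sets choose a maximal $\Lambda'$-invariant $r$-separated subset, and call its points *sites*. Every point of $\Omega$ is within $2\rho$ of a site.

Call $\lambda$ *good* if $\lambda^{-1}a_0$ satisfies the inequalities of Lemma 3. For such $\lambda$ and all $s\in S$, the labelled sets $P_{\lambda s}$ and $P_\lambda$ are arbitrarily close on the $50\rho$-neighbourhood of $\lambda K$, provided that $\eta$ is small. Call a site *good* if it comes from a good $\lambda$ and is more than $50\rho$ from the horoballs.

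Within $20\rho$ of a good site, the points from which the sites were selected form tiny clusters around the points of $P_\lambda$. Exactly one point is selected from each cluster. So the sites there form a small perturbation of $P_\lambda$, and they inherit consistent labels.

Modulo $\Lambda'$, only $O(\varepsilon t)$ sites are within $50\rho$ of the horoballs, by comparison of volumes. At most $C_K\eta|A|$ sites come from bad $\lambda$, where $C_K$ does not depend on $\eta$. Thus, for small $\eta$, all but $O(\varepsilon t)$ sites are good.

*Step 2: polyhedra.* To a site $y$ associate the function $\cosh\operatorname{dist}(\cdot,y)$. To a horoball associate the exponential of the signed distance from its boundary, the distance being negative inside. All these functions are linear in the hyperboloid model. The sets on which one of them is smallest give a locally finite decomposition of $\mathbb H^3$ into convex polyhedra.

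The polyhedron of a horoball contains it and lies in its $2\rho$-neighbourhood. By convexity, its boundary meets each geodesic from the centre of the horoball exactly once. Hence the polyhedra of the sites, taken modulo $\Lambda'$, form a decomposition of the compact core $Y$. Each lies within $2\rho$ of its site, so each is embedded and has $O(1)$ faces. Call a polyhedron good or bad according to its site.

Let $W$ be the union of the good polyhedra. For small $\eta$, each of them has the same labelled combinatorics as the corresponding cell of $\mathcal V$, and the same volume up to a factor $1+O(\varepsilon)$. The labels define a map $f\colon W\to X$, simplicial on the barycentric subdivisions. It is a local homeomorphism on the interior of $W$.

If two labels are adjacent in $\mathcal V$, adjacency pairs off the good polyhedra with these labels, with $O(\varepsilon t)$ exceptions. Since $X$ is connected, all labels occur equally often, up to $O(\varepsilon t)$. The volume of $W$ is $tv_3+O(\varepsilon t)$. Therefore each label occurs $d+O(\varepsilon t)$ times.

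*Step 3: cells.* Fix, independently of $\varepsilon$, a subdivision of the barycentric subdivision of $\mathcal V$ in which the skeleta of $\mathcal C$ are subcomplexes. Pull it back by $f$, and extend it over the rest of $Y$ by coning, in order of increasing dimension. Each polyhedron receives $O(1)$ simplices.

A *candidate* is a component of the preimage of an open cell of $\mathcal C$ whose closure lies in the interior of $W$. It covers that cell, and hence maps onto it homeomorphically. The open cells of $\mathcal C$ are simply connected and contain $O(1)$ simplices. So every open simplex farther than some fixed combinatorial distance from the bad polyhedra lies in a candidate.

Proceed from dimension 3 down to dimension 0. Declare a candidate to be a *lift* if every open simplex having a face in it lies either in that candidate or in a lift of higher dimension. The open simplices outside the lifts form a subcomplex containing $\partial Y$. Keep them as cells.

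The frontier of a $k$-dimensional lift consists of simplices in cells of lower dimension. Thus we have a cell decomposition, and property 2 holds by construction. The retained simplices lie at a bounded combinatorial distance from the bad polyhedra, so there are $O(\varepsilon t)$ of them. This gives properties 1 and 3. $\square$

*Proof of Theorem 4.* Thicken the cells of Lemma 4 outside $\partial_-Y$ to handles, using the second derived subdivision. A lift thickens just as its image does in $X$, and a retained simplex thickens in the usual way. Each side of a 2-cell gives one intersection with the belt circle of the corresponding edge. Cancel the 0-handles and the 3-handles.

We obtain a diagram $H'$ of $Y$. Its number of $\alpha$-curves is the number of edges minus the number of vertices outside $\partial_-Y$, that is, $(g-1)d+O(\varepsilon d)$. By Theorem 3, it has a perfect weighting $p'$ with
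$$v(p')\ge tv_3=d\operatorname{Vol}X .$$
Extend $p'$ by zero to the intersections on erased curves.

The nodes on curves that are not lifts contribute $O(\varepsilon d)$ both to the mass and to $v(p')$. For a node $x$ of $H$ on a curve $\alpha_i$, let $p_x$ be the mean of $p'$ at the corresponding nodes on all lifts of $\alpha_i$. The sums $s_i$ of $p$ along the $\alpha_i$ are at most 1. The sums along the $\beta$-curves are at most $1+O(\varepsilon)$. The mass of $p$ is $g-1+O(\varepsilon)$.

On a lift of $\alpha_i$, the weights $p'$ have sum 1, or sum 0 if that curve was erased. Append a coordinate equal to 0 or 1, respectively, to obtain a point of a simplex. This does not change the value of $v$. Lemma 1 now gives
$$\operatorname{Vol}X\le v(p)+\sum_iv(1-s_i)+O(\varepsilon).$$

Let $\varepsilon\to0$ and pass to a convergent subsequence. The limit is a weighting of mass $g-1$, so $\sum_i(1-s_i)=1$. By Lemma 1 again, $\sum_iv(1-s_i)\le g\,v(1/g)$. $\square$

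## 5. Links: the volume and the determinant

Take a connected link diagram with $c$ crossings, and mark two regions adjacent along an arc. Its *Kauffman graph* $G$ has a black vertex for each crossing and a white vertex for each of the $c$ unmarked regions. It has an edge for each corner of an unmarked region. This is a plane bipartite graph.

The perfect matchings of $G$ correspond bijectively to the spanning trees of a checkerboard graph of the diagram [15]. For an alternating diagram, their number is $\det L$ [7].

**Theorem 5.** *Let $L\subset S^3$ be a hyperbolic link, and let $G$ be the Kauffman graph of any of its diagrams. Then*
$$\operatorname{Vol}(S^3\setminus L)\le\Phi(G)\le\pi\log\bigl(Z(G)^2-2\bigr).$$
*In particular, every hyperbolic alternating link satisfies*
$$\operatorname{Vol}(S^3\setminus L)<2\pi\log\det L .$$

*Proof.* The diagram is connected because $L$ is nonsplit. We use the standard handle decomposition of the link exterior associated with it; compare [18]. There are two 0-handles, above and below the projection sphere, and a 1-handle through each region. There is a 2-handle for each crossing, running once over the 1-handle at each of its four corners. The cores of the two marked 1-handles form a meridian.

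Orient $L$, and let $l$ be its number of components. Let $X_k$ be the $k$-fold cyclic branched cover in which every meridian maps to $1\in\mathbb Z/k$. It covers, with degree $k$, the orbifold with cone angle $2\pi/k$ along $L$. By Thurston's Dehn filling theorem for orbifolds [23], $X_k$ is hyperbolic for large $k$, and
$$\operatorname{Vol}X_k/k\longrightarrow\operatorname{Vol}(S^3\setminus L).$$

Lift the handles to $X_k$. Each of the $l$ filling solid tori adds a 3-handle and a 2-handle, the latter attached along a lifted meridian with $O(k)$ nodes. The lifts of the marked 1-handles form a single cycle through all $2k$ 0-handles. Use $2k-1$ of them to cancel all but one 0-handle. Cancel also $l-1$ of the 3-handles.

This gives a diagram of genus $g=kc+1$. At most $l+1$ of its curves are not lifts of vertices of $G$; call them *exceptional*. They contain $O(k)$ nodes. Every other node is a lift of an edge of $G$.

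Let $p$ be the weighting given by Theorem 4, extended by zero to erased nodes. The exceptional curves carry mass at most $l+1$. Since $|v(s)|\le C\sqrt s$, their nodes contribute $O(\sqrt k)$ to $v(p)$, by the Cauchy–Schwarz inequality. The term $g\,v(1/g)$ is also $O(\sqrt k)$.

The lifts of the edges of $G$ carry mass at least $kc-l-1$. At each lift of a white vertex, append to their weights the *remainder* needed to make the sum 1. The $kc$ remainders have sum at most $l+1$, so the sum of their values under $v$ is $O(\sqrt k)$ in absolute value.

Average over the $k$ sheets. We obtain a weighting $\bar p$ of $G$ of mass $c-O(1/k)$, with averaged remainders $O(1/k)$. Lemma 1 gives
$$\operatorname{Vol}X_k/k\le v(\bar p)+O(k^{-1/2}).$$
A subsequence of these weightings converges to a perfect weighting. Therefore $\operatorname{Vol}(S^3\setminus L)\le\Phi(G)$.

In particular, $\Phi(G)>0$. If $G$ had only one perfect matching, that would be its only perfect weighting, and $\Phi(G)$ would be zero. Hence $Z(G)\ge2$, and Theorem 2 completes the proof. $\square$

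**Remarks.** 1. The constant $2\pi$ is optimal. For the alternating knots of [6] that converge to the infinite square weave, both $\operatorname{Vol}/c$ and $2\pi\log\det/c$ tend to $4v(1/4)\approx3.6639$, the volume of the regular ideal octahedron. Thus both inequalities of Theorem 5 are asymptotically sharp.

2. Theorem 2 is a planar strengthening of Schrijver's bound [21] for regular bipartite graphs. For example, the constant weighting $1/3$ shows that a plane cubic bipartite graph with $2n$ vertices has at least $e^{nv_3/\pi}\approx1.381^n$ perfect matchings. Without planarity the best base is $4/3$. Comparison with two-sheeted covers, which we used to make the inequality strict, is the main tool in Csikvári's proof [8] of Schrijver's theorem.

3. The quantity $\Phi(G)$ is suggested by the absolute values of the terms in the state sum for Kashaev's invariant [14, 24]. Our argument does not prove the volume conjecture. We evaluate a state sum asymptotically only for coloured covers, where its phase is stationary at its largest term.
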